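\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\title{Supersolvable Galois groups of function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\SL}{SL}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\Kbar}{\overline{K}}

\begin{document}

\begin{abstract}
We show that every finite supersolvable group is a regular Galois group over every field whose absolute Galois group is finitely generated. We also solve the inverse Galois problem for $\ell$-groups over every function field, and more generally every Hilbertian field, which contains a primitive $\ell$th root of unity (a fourth root if $\ell=2$). The covers are assembled from abelian pieces by means of Ramsey's theorem, which takes the place of patching.
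\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Our main result is the following case of the regular inverse Galois problem.

\begin{theorem}\label{thm:supersolvable}
Let $K$ be a field whose absolute Galois group is small, and let $G$ be a finite supersolvable group. There is a Galois extension $F/K(T)$ with group $G$ such that $F$ is regular over $K$.
\end{theorem}

A profinite group is \textit{small} if it has finitely many open subgroups of each index. Every topologically finitely generated profinite group is small. Thus the theorem applies to the fixed field of any finite set of automorphisms of $\overline{\Q}$, and to every group of prime power order. The conclusion was known for fields of positive characteristic, by Shafarevich's theorem, and for large fields, by Harbater \cite{Harbater} and Pop \cite{Pop}. Junker and Koenigsmann \cite{JK} conjecture that every infinite field with finitely generated absolute Galois group is large. As far as we know this is open, and we do not assume it.

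Our second result puts no restriction on the absolute Galois group of the ground field.

\begin{theorem}\label{thm:Hilbertian}
Let $L$ be a function field over an arbitrary field, or more generally a Hilbertian field, and let $\ell$ be a prime. If $L$ has characteristic $0$, assume that it contains a primitive $\ell$th root of unity, and a primitive fourth root of unity if $\ell=2$. Then every finite $\ell$-group is a Galois group over $L$.
\end{theorem}

The root of unity required here does not depend on the order or the exponent of the group. For example, every finite $2$-group is a Galois group over $K(T)$ for every field $K$ in which $-1$ is a square.

We obtain Theorem \ref{thm:supersolvable} by induction from the following statement about split embedding problems.

\begin{theorem}\label{thm:embedding}
Let $K$ be a field of characteristic $0$ whose absolute Galois group is small, and let $E/K(T)$ be a finite Galois extension with group $H$. Let $P$ be a finite nilpotent group with an action of $H$, and assume that $P$ is generated by $H$-stable abelian subgroups. Then $E$ is contained in a Galois extension $F/K(T)$ such that $\Gal(F/K(T))\cong P\rtimes H$, compatibly with the maps to $H$, and $\Gal(F\Kbar/E\Kbar)=P$.
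\end{theorem}

Theorem \ref{thm:Hilbertian} comes from applying one of the next two results to the field of algebraic numbers in $L$.

\begin{theorem}\label{thm:few classes}
Let $K$ be a field of characteristic $0$ and let $\ell$ be a prime. If $K(\mu_\ell)$ has finitely many $\ell$th power classes, then every finite $\ell$-group is a regular Galois group over $K$.
\end{theorem}

\begin{theorem}\label{thm:many classes}
Let $K$ be an algebraic extension of $\Q$ which has infinitely many cyclic extensions of prime degree $\ell$. If $\ell=2$, assume that $K$ has only finitely many orderings. Then every finite $\ell$-group is a Galois group over $K$.
\end{theorem}

Together they give a dichotomy for an arbitrary field of characteristic $0$ containing the roots of unity in Theorem \ref{thm:Hilbertian}: either all finite $\ell$-groups are Galois groups over it, or all of them are regular Galois groups over it. Standard group theory then enlarges the class of groups in our first two theorems.

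\begin{corollary}\label{cor:larger class}
Let $G$ be a finite solvable group, and let $N\subset G$ be a normal subgroup whose Sylow subgroups are abelian.
\begin{enumerate}
\item If $G/N$ is supersolvable, then $G$ is a regular Galois group over every field with small absolute Galois group.
\item If $G/N$ is nilpotent, then $G$ is a Galois group over every Hilbertian field which satisfies the hypothesis of Theorem \ref{thm:Hilbertian} for each prime dividing $|G|$.
\end{enumerate}
\end{corollary}

\begin{remark}
These results fall short of the full inverse Galois problem for function fields. They give no new regular realizations over $\Q$, and we have not been able to remove the roots of unity from Theorem \ref{thm:Hilbertian}. A case left open is $L=K(T)$, where $\ell$ is odd and $K$ is the maximal pro-$\ell$ extension of $\Q$.
\end{remark}

We outline the construction for an $\ell$-group $G$ with generators $g_1,\dots,g_d$. Start with a long sequence of cyclic covers of the line, defined over $K$, whose branch divisors $D_1,D_2,\dots$ in $\A^1$ are disjoint. By assigning one of the $g_j$ to each of finitely many $D_i$ we get a $G$-cover over $\Kbar$, and the problem is to descend it to $K$. The obstruction takes values in the group algebra $\F_\ell[G]$. Because the augmentation ideal is nilpotent, the obstruction is a polynomial function of bounded degree of the set of divisors used. The hypothesis on $K$ leaves only finitely many possibilities for the Galois action on the fundamental group of the complement of a bounded number of the $D_i$. By Ramsey's theorem we may therefore pass to a subsequence on which this action depends only on the number of divisors. We then assign each $g_j$ to a block of $q$ consecutive divisors, where $q$ is a large power of $\ell$. Each term of the obstruction which mixes different blocks occurs with multiplicity divisible by $\ell$. What remains is the obstruction for a cyclic cover, which is zero.

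Several ideas in this argument have earlier sources. Building a cover out of cyclic ones goes back to Harbater \cite{Harbater}, who glues them over a complete field. Ramsey theory was applied to fields with finitely generated Galois group by Im and Larsen \cite{IL}, who used the Hales--Jewett theorem to find points on split hyperelliptic curves. Alon and Beigel \cite{AB} use Ramsey's theorem to replace a polynomial of low degree by a symmetric one, whose values are then periodic. The use of many superfluous generators to kill an obstruction resembles Shafarevich's shrinking procedure \cite[\S9.6]{NSW}. The arithmetic input to Theorem \ref{thm:many classes} is a theorem of Harpaz and Wittenberg \cite{HW}.

We close with some history. It is conjectured that every finite group is a Galois group over every Hilbertian field, and even a regular Galois group over every field \cite{DD}. If the extension is not required to be Galois, every finite group occurs as an automorphism group. This was proved by Legrand and Paran \cite{LP} for Hilbertian fields and, in a geometric form, by Bragg \cite{Bragg} for function fields over an arbitrary field. Bragg also shows that a regular realization over $K(T)$ yields one over every regular function field over $K$, so Theorems \ref{thm:supersolvable} and \ref{thm:few classes} extend to all of these. Among solvable groups, the semiabelian groups are regular over every field, but not every $\ell$-group is semiabelian \cite{Dentzer}. All finite groups are regular over large fields, and over certain other fields constructed by Koenigsmann \cite{Koenigsmann} and Ye \cite{Ye}. The fixed field of finitely many automorphisms of $\overline{\Q}$ is large for almost all choices of the automorphisms \cite[Chapter 18]{FJ}; Theorem \ref{thm:supersolvable} holds for every choice. Basten's thesis \cite{Basten} states that nilpotent groups are regular over $\Q^{\mathrm{ab}}$, which would give Theorem \ref{thm:Hilbertian} for fields containing all roots of unity. We do not use that statement.

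\subsection{Organization of this paper}
The combinatorial part of the argument is in \S\ref{sec:subsets}. We use it in \S\ref{sec:gluing} to glue covers of the line, and in \S\ref{sec:algebraic} to study algebraic extensions of $\Q$. The statements above are proved in \S\ref{sec:proofs}.

\subsection{Notations}
Throughout, $\ell$ is a prime. We write $\Gamma_K$ for the absolute Galois group of a field $K$, and $\Phi(G)$ for the Frattini subgroup of a group $G$. Homomorphisms and cocycles on profinite groups are continuous. A small profinite group has finitely many homomorphisms to any given finite group.

A finite group $G$ is a \textit{regular Galois group over} $K$, or simply \textit{regular over} $K$, if there is a Galois extension $F/K(T)$ with group $G$ such that $F$ and $\Kbar$ are linearly disjoint over $K$. It is then regular over every extension of $K$, and it is a Galois group over every Hilbertian extension of $K$. A \textit{function field} is a finitely generated extension of transcendence degree $1$ of some field. Function fields are Hilbertian \cite[Theorem 13.4.2]{FJ}.

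\section{Polynomial functions of subsets}\label{sec:subsets}

Let $I$ be a finite set of integers, and let $\varphi$ be a function from the subsets of $I$ to an $\F_\ell$-vector space. Put
\[
\widehat{\varphi}(R)=\sum_{S\subset R}(-1)^{|R\setminus S|}\varphi(S),
\qquad\text{so that}\qquad
\varphi(S)=\sum_{R\subset S}\widehat{\varphi}(R).
\]

\begin{definition}
The function $\varphi$ has \textit{degree at most} $c$ if $\widehat{\varphi}(R)=0$ whenever $|R|>c$.
\end{definition}

This property is preserved by sums and by composition with linear maps. Our examples come from the following lemma. Products indexed by a set of integers are always taken in increasing order.

\begin{lemma}\label{lem:degree}
Let $G$ be a finite group and let $P\subset G$ be a normal $\ell$-subgroup. There is an integer $c\geq 1$, depending only on $G$ and $P$, with the following property. Let $\mathcal{F}$ be a profinite group topologically generated by a finite set $\mathcal{X}$, and let $\rho_S:\mathcal{F}\to G$ be homomorphisms indexed by the subsets $S$ of a finite set $I\subset\Z$. Suppose that for each $x\in\mathcal{X}$ there are elements $p_i(x)\in P$ and $h(x)\in G$ such that
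\[
\rho_S(x)=\Bigl(\prod_{i\in S}p_i(x)\Bigr)h(x)\qquad\text{for all }S\subset I.
\]
Then for every $w\in\mathcal{F}$ the function $S\mapsto\rho_S(w)\in\F_\ell[G]$ has degree at most $c$.
\end{lemma}
\begin{proof}
Let $J\subset\F_\ell[G]$ be the two-sided ideal generated by the elements $p-1$ with $p\in P$. The augmentation ideal of $\F_\ell[P]$ is nilpotent and $P$ is normal, so we may choose $c\geq1$ with $J^{c+1}=0$.

The $\rho_S$ all factor through one finite quotient of $\mathcal{F}$, in which $w$ is a product of elements of $\mathcal{X}$. Let $\varepsilon_i(S)$ be $1$ if $i\in S$ and $0$ otherwise. Then $\rho_S(w)$ is a product in which each factor is either independent of $S$ or of the form $1+\varepsilon_i(S)u$ with $u\in J$. Expanding and using $\varepsilon_i^2=\varepsilon_i$, we find
\[
\rho_S(w)=\sum_{R\subset I}\Bigl(\prod_{i\in R}\varepsilon_i(S)\Bigr)a_R=\sum_{R\subset S}a_R,
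\]
where $a_R\in J^{|R|}$ does not depend on $S$. Thus $a_R=0$ for $|R|>c$.
\end{proof}

The next lemma says that a polynomial function which is symmetric enough does not see a complete block.

\begin{lemma}\label{lem:blocks}
Let $q>c$ be a power of $\ell$, and let $I=B_1\sqcup\dots\sqcup B_d$ with $|B_j|=q$ for all $j$. Let $B$ be either the empty set or one of the $B_j$. Let $\varphi$ be a function of degree at most $c$ on the subsets of $I$. Suppose that, for $|S|\leq c$, the value $\varphi(S)$ depends only on the set $S\cap B$ and on the integers $|S\cap B_j|$. Then $\varphi(I)=\varphi(B)$.
\end{lemma}
\begin{proof}
A permutation of $I$ which preserves each $B_j$ and fixes $B$ pointwise preserves the values of $\varphi$ on sets of size at most $c$, and hence those of $\widehat{\varphi}$. We have $\varphi(I)=\sum_{|R|\leq c}\widehat{\varphi}(R)$. Collect the terms according to the set $R\cap B$ and the integers $k_j=|R\cap B_j|$. The terms in one class are equal, and their number is
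\[
\prod_{j\,:\,B_j\neq B}\binom{q}{k_j}.
\]
Since $k_j\leq c<q$, this number is divisible by $\ell$ unless $k_j=0$ whenever $B_j\neq B$. Only the terms with $R\subset B$ survive, and their sum is $\varphi(B)$.
\end{proof}

We obtain the required symmetry from Ramsey's theorem, in the following form.

\begin{theorem}[Ramsey \cite{Ramsey}]\label{thm:Ramsey}
Given positive integers $k$, $r$ and $s$, there is an integer $N$ with the following property. If the subsets of $\{1,\dots,N\}$ of size at most $k$ are colored with $r$ colors, then there is a set $I\subset\{1,\dots,N\}$ of size $s$ such that the color of a subset of $I$ of size at most $k$ depends only on its size.
\end{theorem}

Here is a first application. It is needed in \S\ref{sec:algebraic}, and it is also a simple model for the argument of \S\ref{sec:gluing}.

\begin{proposition}\label{prop:few relations}
Let $\Gamma$ be a pro-$\ell$ group such that $H^1(\Gamma,\F_\ell)$ is infinite and $H^2(\Gamma,\F_\ell)$ is finite. Then every finite $\ell$-group $P$ is a quotient of $\Gamma$.
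\end{proposition}
\begin{proof}
By \cite[\S3.9]{NSW}, $\Gamma$ is the quotient of a free pro-$\ell$ group $\mathcal{F}$ on an infinite basis by the closed normal subgroup generated by finitely many elements $w_1,\dots,w_t$. Choose distinct basis elements $y_1,y_2,\dots$, and let $g_1,\dots,g_d$ generate $P$. Take $c$ as in Lemma \ref{lem:degree} for $G=P$, and let $q>c$ be a power of $\ell$.

For a finite set $S$ of positive integers and a map $f:S\to\{1,\dots,d\}$, let $\rho_f:\mathcal{F}\to P$ send $y_i$ to $g_{f(i)}$ for $i\in S$ and send all other basis elements to $1$. Identify $S$ with $\{1,\dots,|S|\}$ by the increasing bijection, and color $S$ by the function
\[
f\mapsto(\rho_f(w_1),\dots,\rho_f(w_t)).
\]
Sets of size at most $c$ receive finitely many colors. Apply Theorem \ref{thm:Ramsey} with $k=c$ to get a set $I$ of size $dq$. Cut $I$ into consecutive blocks $B_1<\dots<B_d$ of size $q$, and let $f:I\to\{1,\dots,d\}$ take the value $j$ on $B_j$.

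For $S\subset I$ put $\rho_S=\rho_{f|_S}$. These homomorphisms factor through the free pro-$\ell$ group on the $y_i$ with $i\in I$. By Lemma \ref{lem:degree}, each function $S\mapsto\rho_S(w_e)$ has degree at most $c$. By the choice of $I$, its value on a set $S$ of size at most $c$ depends only on the integers $|S\cap B_j|$. Lemma \ref{lem:blocks} with $B=\emptyset$ gives $\rho_I(w_e)=\rho_\emptyset(w_e)=1$ for every $e$. Hence the surjection $\rho_I:\mathcal{F}\to P$ factors through $\Gamma$.
\end{proof}

\section{Gluing covers of the affine line}\label{sec:gluing}

In this section $K$ is a subfield of $\C$, and $\Kbar$ is its algebraic closure in $\C$. Let $E/K(T)$ be a finite Galois extension with group $H$. After a translation we may assume that it is unramified at $T=0$. Let $Z\subset\Kbar$ be its set of finite branch points, put $U=\A^1_K\setminus Z$, and let $\pi:X\to U$ be the normalization of $U$ in $E$. This is a connected $H$-torsor, so it corresponds to a surjection $\rho_0:\pi_1(U,0)\to H$.

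For a finite $\Gamma_K$-stable set $D\subset\Kbar$ disjoint from $Z\cup\{0\}$, write
\[
\Pi_D=\pi_1(U\setminus D,0),\qquad \mathcal{F}_D=\pi_1((U\setminus D)_{\Kbar},0).
\]
The rational base point gives a decomposition $\Pi_D=\mathcal{F}_D\rtimes\Gamma_K$. For $D'\subset D$ the surjection $\Pi_D\to\Pi_{D'}$ respects these decompositions. We use it without comment to pull back homomorphisms and cocycles.

Let $n>1$ be a power of $\ell$. We regard $A=(\Z/n)[H]$ as a $\Pi_D$-module through $\rho_0$. Our first task is to produce the pieces to be glued.

\begin{lemma}\label{lem:pieces}
There are pairwise disjoint nonempty finite $\Gamma_K$-stable subsets $D_1,D_2,\dots$ of $\Kbar\setminus(Z\cup\{0\})$, all of the same size, and cocycles $z_i:\Pi_{D_i}\to A$, such that
\begin{enumerate}
\item $z_i$ vanishes on $\Gamma_K$, and
\item if $x\in\mathcal{F}_{D_i}$ generates an inertia group at a point of $D_i$, then $z_i(x)$ generates $A$ as an $H$-module.
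\end{enumerate}
If $E=K(T)$, we may take the $D_i$ to be contained in $K(\mu_n)$.
\end{lemma}
\begin{proof}
Let $\Delta$ be the set of primitive $n$th roots of unity. The largest abelian quotient of exponent $n$ of $\pi_1(\A^1_{\Kbar}\setminus\Delta,0)$ is the Galois module $\bigoplus_{\zeta\in\Delta}\mu_n$, where the summand indexed by $\zeta$ is the image of inertia at $\zeta$. Map this summand to $\Z/n$ by sending the element $\zeta$ to $1$. The resulting homomorphism is $\Gamma_K$-invariant. It therefore extends to a character
\[
\theta:\pi_1(\A^1_K\setminus\Delta,0)\to\Z/n
\]
which is trivial on $\Gamma_K$ and totally ramified at each point of $\Delta$.

Next we choose a nonzero function $h\in\mathcal{O}(X)$ which vanishes on $\pi^{-1}(0)$ and is such that $\gamma h/h$ is transcendental over $K$ for every $\gamma\neq1$ in $H$. If $E=K(T)$, take $h=T$. In general, let $u\in\mathcal{O}(X)$ be a primitive element for $E/K(T)$. Replacing $u$ by $u+T$ if necessary, we may assume that $u$ is transcendental over $K$. We claim that $h=T(u+a)$ works for all but finitely many $a\in\Q$. Indeed, fix $\gamma\neq1$, and suppose that
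\[
\gamma u+a=\kappa(u+a),\qquad \gamma u+a'=\kappa'(u+a')
\]
with $a\neq a'$ and with $\kappa,\kappa'$ algebraic over $K$. Subtracting, and using that $u$ is transcendental, we get $\kappa=\kappa'=1$. Then $\gamma u=u$, a contradiction.

The function $h$ is nonzero and has a zero, so it is nonconstant on each geometric component of $X$. For a positive integer $\lambda$ put
\[
Y_\lambda=\{y\in X(\Kbar): h(y)\in\lambda\Delta\}.
\]
These finite sets are $\Gamma_K$-stable, pairwise disjoint, and disjoint from $\pi^{-1}(0)$. For all but finitely many $\lambda$, the map $h$ is \'etale along $Y_\lambda$, and $Y_\lambda$ has a fixed positive cardinality. If $y$ and $\gamma y$ both lie in $Y_\lambda$ for some $\gamma\neq1$, then $h(\gamma y)^n=h(y)^n$. By the choice of $h$, this equation has finitely many solutions $y$. Hence $\pi$ is injective on $Y_\lambda$ for all but finitely many $\lambda$. Likewise, $\pi(Y_\lambda)$ avoids any given finite set for all but finitely many $\lambda$. We may therefore choose $\lambda_1<\lambda_2<\cdots$ having all these properties, in such a way that the sets $D_i=\pi(Y_{\lambda_i})$ are pairwise disjoint. When $E=K(T)$, we have $D_i=\lambda_i\Delta\subset K(\mu_n)$.

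Put $X_i=\pi^{-1}(U\setminus D_i)$. Pulling back $\theta$ along $h/\lambda_i$ gives a class in
\[
H^1(X_i,\Z/n)=H^1(U\setminus D_i,\pi_*(\Z/n))=H^1(\Pi_{D_i},A).
\]
This class is trivial on $\pi^{-1}(0)$, because $h$ vanishes there and $\theta$ is trivial at $0$. It is therefore represented by a cocycle $z_i$ which vanishes on $\Gamma_K$. Let $x$ generate an inertia group at $b\in D_i$. Then $x$ acts trivially on $A$, and the coordinates of $z_i(x)$ are the local monodromies of the pulled back torsor at the $|H|$ points above $b$. Exactly one of these points lies in $Y_{\lambda_i}$. The monodromy there generates $\Z/n$, and at the other points it is zero. This proves (2).
\end{proof}

We now come to the main construction.

\begin{proposition}\label{prop:gluing}
Let $P$ be a finite $\ell$-group with an action of $H$. Assume that $P$ is generated by $H$-stable abelian subgroups, and put $G=P\rtimes H$. Suppose that one of the following holds.
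\begin{enumerate}
\item[(a)] The group $\Gamma_K$ is small.
\item[(b)] $E=K(T)$, and $K(\mu_\ell)$ has finitely many $\ell$th power classes.
\end{enumerate}
Then for some $D$ there is a homomorphism $\rho:\Pi_D\to G$ lifting $\rho_0$ such that $\rho(\mathcal{F}_D\cap\ker\rho_0)=P$.
\end{proposition}
\begin{proof}
We may assume that $P\neq1$. Let $n$ be the exponent of $P$. Every element of an $H$-stable abelian subgroup of $P$ is the image of $1$ under an $H$-equivariant homomorphism $A\to P$. So we may choose $H$-equivariant homomorphisms $\iota_1,\dots,\iota_d:A\to P$ whose images generate $P$. Let $c$ be as in Lemma \ref{lem:degree}, and let $q>c$ be a power of $\ell$. Take $D_i$ and $z_i$ as in Lemma \ref{lem:pieces}, and fix a numbering of the $m$ points of each $D_i$.

Let $N$ be a large integer, to be specified after Claim \ref{claim:finite}. For $S\subset\{1,\dots,N\}$ put $D_S=\bigcup_{i\in S}D_i$, and abbreviate $\Pi_{D_S}$ and $\mathcal{F}_{D_S}$ to $\Pi_S$ and $\mathcal{F}_S$. Choose a standard system of loops $x_b$ in $\C$, based at $0$, around the points $b$ of $Z\cup D_1\cup\dots\cup D_N$. By the Riemann existence theorem, $\mathcal{F}_S$ is the free profinite group on the $x_b$ with $b\in Z\cup D_S$. For $S'\subset S$, the map $\mathcal{F}_S\to\mathcal{F}_{S'}$ kills the $x_b$ with $b\in D_{S\setminus S'}$ and preserves the others. In particular $z_i(x_b)=0$ unless $b\in Z\cup D_i$, and $\rho_0(x_b)=1$ unless $b\in Z$.

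Given a map $f:S\to\{1,\dots,d\}$, define $\rho_f:\mathcal{F}_S\to G$ by
\begin{equation}\label{eq:rho}
\rho_f(x_b)=\Bigl(\prod_{i\in S}\iota_{f(i)}\bigl(z_i(x_b)\bigr)\Bigr)\rho_0(x_b).
\end{equation}
The pullback of $\rho_f$ to $\mathcal{F}_{S'}$, for any $S'\supset S$, is given by the same formula. For $\sigma\in\Gamma_K$ and $b\in Z\cup D_1\cup\dots\cup D_N$, put
\[
\delta_f(\sigma,b)=\rho_f(\sigma x_b\sigma^{-1})-\rho_0(\sigma)\rho_f(x_b)\rho_0(\sigma)^{-1}\in\F_\ell[G].
\]
This may be computed in any $\Pi_{S'}$ with $S'\supset S$ and $b\in Z\cup D_{S'}$. It vanishes for all $\sigma$ and all $b\in Z\cup D_S$ if and only if $\rho_f$ extends to a homomorphism $\Pi_S\to G$ which agrees with $\rho_0$ on $\Gamma_K$.

\begin{claim}\label{claim:constant}
If $f$ is constant, or if $S$ is empty, then $\delta_f(\sigma,b)=0$ for all $\sigma$ and $b$.
\end{claim}
\begin{proof}
Suppose that $f$ takes only the value $j$. Since $\sum_{i\in S}z_i$ is a cocycle and $\iota_j$ is equivariant, the formula
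\[
\gamma\mapsto\iota_j\Bigl(\sum_{i\in S}z_i(\gamma)\Bigr)\rho_0(\gamma)
\]
defines a homomorphism $\Pi_S\to G$. It agrees with $\rho_f$ on the generators of $\mathcal{F}_S$, and with $\rho_0$ on $\Gamma_K$.
\end{proof}

We next define a coloring. If $|S|=k$, then the increasing bijection $S\to\{1,\dots,k\}$ and the numberings of the $D_i$ identify $\mathcal{F}_S$ with the free profinite group $\mathcal{F}^{(k)}$ on the set
\[
Z\sqcup\bigl(\{1,\dots,k\}\times\{1,\dots,m\}\bigr).
\]
The \textit{color} of $S$ consists of two pieces of data, both expressed through this identification:
\begin{itemize}
\item the action of $\Gamma_K$ on the finite set $\Hom(\mathcal{F}^{(k)},G)$ induced by conjugation in $\Pi_S$, and
\item the list of the elements $z_i(x_b)\in A$, for $i\in S$ and $b\in Z\cup D_S$.
\end{itemize}

\begin{claim}\label{claim:finite}
The colors of the sets of size at most $c+1$ belong to a finite set which does not depend on $N$ or on the choice of loops.
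\end{claim}
\begin{proof}
This is clear for the second piece of data. The first is a homomorphism from $\Gamma_K$ to a finite symmetric group depending only on $k$. In case (a) there are finitely many of these.

In case (b) we have $G=P$, $Z=\emptyset$ and $D_S\subset K(\mu_n)$. Every homomorphism $\mathcal{F}_S\to G$ factors through the maximal pro-$\ell$ quotient of $\mathcal{F}_S$. The Frattini quotient of this pro-$\ell$ group is $\bigoplus_{b\in D_S}\mu_\ell$, on which $\Gamma_{K(\mu_n)}$ acts trivially. The automorphisms of a finitely generated pro-$\ell$ group which are trivial on its Frattini quotient form a pro-$\ell$ group, so $\Gamma_{K(\mu_n)}$ acts on $\Hom(\mathcal{F}_S,G)$ through an $\ell$-group. As $K(\mu_n)/K(\mu_\ell)$ is an $\ell$-extension, the action of $\Gamma_K$ factors through $\Gal(\Omega/K)$, where $\Omega$ is the maximal pro-$\ell$ extension of $K(\mu_\ell)$. By Kummer theory and the hypothesis, $\Gal(\Omega/K(\mu_\ell))$ has finite Frattini quotient. Hence $\Gal(\Omega/K)$ is topologically finitely generated, and again there are finitely many possible actions.
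\end{proof}

By Claim \ref{claim:finite} and Theorem \ref{thm:Ramsey}, we may take $N$ so large that there is a set $I\subset\{1,\dots,N\}$ of size $dq$ in which the color of a subset of size at most $c+1$ depends only on its size. Cut $I$ into consecutive blocks $B_1<\dots<B_d$ of size $q$. From now on, $f:I\to\{1,\dots,d\}$ is the map which takes the value $j$ on $B_j$.

\begin{claim}\label{claim:descent}
We have $\delta_f(\sigma,b)=0$ for all $\sigma\in\Gamma_K$ and all $b\in Z\cup D_I$.
\end{claim}
\begin{proof}
Fix $\sigma$ and $b$, and put $\varphi(S)=\delta_{f|_S}(\sigma,b)$ for $S\subset I$. By \eqref{eq:rho} and Lemma \ref{lem:degree}, applied to the elements $\sigma x_b\sigma^{-1}$ and $x_b$ of $\mathcal{F}_I$, the function $\varphi$ has degree at most $c$.

If $b\in Z$, put $B=\emptyset$ and $S^+=S$. If $b\in D_i$ with $i\in B_j$, put $B=B_j$ and $S^+=S\cup\{i\}$. In both cases $\varphi(S)$ may be computed in $\Pi_{S^+}$. Let $k=|S^+|$, and transport everything to $\mathcal{F}^{(k)}$. Then $\varphi(S)$ is determined by the color of $S^+$, the position of $x_b$ among the generators, the position of $S$ inside $S^+$, and the values of $f$ on $S$ listed in increasing order. Suppose that $|S|\leq c$. Then the color of $S^+$ depends only on $k$. Since the blocks are consecutive, $k$ and the remaining data depend only on $S\cap B$ and on the integers $|S\cap B_1|,\dots,|S\cap B_d|$. Lemma \ref{lem:blocks} now gives $\varphi(I)=\varphi(B)$, and $\varphi(B)=0$ by Claim \ref{claim:constant}.
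\end{proof}

By Claim \ref{claim:descent}, $\rho_f$ extends to a homomorphism $\rho:\Pi_I\to G$ which agrees with $\rho_0$ on $\Gamma_K$. By \eqref{eq:rho} it lifts $\rho_0$. Put $M=\rho(\mathcal{F}_I\cap\ker\rho_0)$. This subgroup of $P$ is normalized by $\rho(\Pi_I)$, which surjects onto $H$. Hence the image of $M$ in $P/[P,P]$ is $H$-stable. For $i\in B_j$ and $b\in D_i$, the loop $x_b$ lies in $\ker\rho_0$ and $\rho(x_b)=\iota_j(z_i(x_b))$. As $z_i(x_b)$ generates $A$ as an $H$-module, the image of $M$ in $P/[P,P]$ contains the image of $\iota_j(A)$. This holds for all $j$, so $M$ surjects onto $P/[P,P]$. Since $P$ is an $\ell$-group, $M=P$.
\end{proof}

\section{Galois groups over algebraic extensions of $\Q$}\label{sec:algebraic}

Let $K$ be an algebraic extension of $\Q$. For a place $v$ of $K$, let $K_v$ be the union of the completions $k_v$ of the number fields $k\subset K$. We say that a nonarchimedean place $v$, of residue characteristic $p$, is \textit{$\ell$-finite} if the power of $\ell$ dividing $[k_v:\Q_p]$ is bounded as $k$ varies. We will treat separately the fields with few such places and those with many.

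\begin{lemma}\label{lem:finite H2}
Suppose that $K$ has finitely many $\ell$-finite places and, if $\ell=2$, finitely many real places. Then $H^2(K,\Z/\ell)$ is finite.
\end{lemma}
\begin{proof}
For a number field $k$, the restriction map
\[
H^2(k,\Z/\ell)\to\bigoplus_vH^2(k_v,\Z/\ell)
\]
is injective, by the Hasse principle for the Brauer group of $k(\mu_\ell)$. We deduce that $H^2(K,\Z/\ell)$ injects into $\prod_vH^2(K_v,\Z/\ell)$. Indeed, let $\alpha$ be a class which vanishes at every place of $K$ and comes from a number field $k$. For each finite extension $k'/k$ inside $K$, consider the finite set of places of $k'$ at which $\alpha$ is nonzero. These sets form an inverse system with empty limit. One of them is therefore empty, and $\alpha=0$.

By local class field theory, $H^2(k_v,\Z/\ell)$ has order at most $\ell$, and it is killed by every extension of $k_v$ of degree divisible by $\ell$. Hence $H^2(K_v,\Z/\ell)$ has order at most $\ell$, and it vanishes unless $v$ is $\ell$-finite, or $\ell=2$ and $v$ is real.
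\end{proof}

For fields with many $\ell$-finite places we use the following theorem.

\begin{theorem}[Harpaz--Wittenberg {\cite[Th\'eor\`eme B]{HW}}]\label{thm:HW}
Let $k$ be a number field, let $P\subset\SL_r(k)$ be a finite nilpotent subgroup, and let $Y$ be a smooth projective compactification of $\SL_r/P$. Then $Y(k)$ is dense in the Brauer--Manin set $Y(\A_k)^{\Br(Y)}$.
\end{theorem}

The places in the next lemma are allowed to lie above $\ell$. We take them in pairs in order to avoid the special case of the Grunwald--Wang theorem.

\begin{lemma}\label{lem:Grunwald}
Let $k$ be a number field, let $P$ be a finite $\ell$-group, and let $C_1,\dots,C_d\subset P$ be cyclic subgroups. Let $v_1,v_1',\dots,v_d,v_d'$ be distinct nonarchimedean places of $k$. There is a homomorphism $\rho:\Gamma_k\to P$ such that, for each $j$, the image of a decomposition group at $v_j$ or at $v_j'$ is conjugate to $C_j$.
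\end{lemma}
\begin{proof}
Embed $P$ in some $\SL_r(k)$. Put $V=\SL_r/P$, with base point $o$, and let $Y$ be a smooth projective compactification of $V$. For any field $k'\supset k$, the boundary map $V(k')\to H^1(k',P)$ is surjective and its fibers are the $\SL_r(k')$-orbits. These orbits are open when $k'$ is a completion of $k$.

As $Y$ is unirational, $\Br(Y)/\Br(k)$ is finite. Thus the group $\mathcal{B}$ of classes $\alpha\in\Br(Y)$ with $\alpha(o)=0$ is finite, and $\Br(Y)=\Br(k)\oplus\mathcal{B}$. Choose a finite set of places $\Sigma$, containing the given ones, such that every $\alpha\in\mathcal{B}$ vanishes on $Y(k_v)$ for all $v\notin\Sigma$. Since $\Br(\SL_r)=\Br(k)$, every $\alpha\in\mathcal{B}$ also vanishes on the orbit $\SL_r(k_v)\cdot o$, for every place $v$.

By the Grunwald--Wang theorem \cite[\S9.2]{NSW}, the image of
\[
H^1(k,C_j)\to\prod_{v\in\Sigma}H^1(k_v,C_j)
\]
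has index at most $2$. Let $e_j$ be an element of the product whose component at $v_j$ is an unramified surjection onto $C_j$ and whose other components are zero. Define $e_j'$ in the same way using $v_j'$. At least one of $e_j$, $e_j'$ and $e_j+e_j'$ comes from a class $\xi_j\in H^1(k,C_j)$. Choose $y_j\in V(k)$ mapping to the image of $\xi_j$ in $H^1(k,P)$. For $\alpha\in\mathcal{B}$, the class $\alpha(y_j)$ vanishes at every place other than $v_j$ and $v_j'$. By reciprocity, its invariants at these two places have sum zero.

Consider the adelic point of $Y$ which equals $y_j$ at $v_j$ and $v_j'$ for each $j$, and equals $o$ at all other places. We have shown that it lies in the Brauer--Manin set. By Theorem \ref{thm:HW} there is a point $y\in V(k)$ which lies in the $\SL_r(k_v)$-orbit of $y_j$ for $v\in\{v_j,v_j'\}$ and every $j$. Any homomorphism representing the class of $y$ in $H^1(k,P)$ has the required property.
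\end{proof}

\section{Proofs of results}\label{sec:proofs}

We begin by recalling why positive characteristic presents no difficulty.

\begin{lemma}\label{lem:char p}
Every finite solvable group $G$ is regular over every field of characteristic $p>0$.
\end{lemma}
\begin{proof}
It suffices to treat $\F_p$. Fix $r>|G|$. By Shafarevich's theorem for global fields \cite[Theorem 9.6.1]{NSW}, $G^r$ is a Galois group over $\F_p(T)$. The constant subextension corresponds to a cyclic quotient $C$ of $G^r$, and $|C|\leq|G|<r$. Hence, for some $i$, the image in $C$ of the $i$th factor is contained in the subgroup generated by the images of the others. The kernel of the $i$th projection then surjects onto $C$, so its fixed field is a regular extension with group $G$.
\end{proof}

In characteristic $0$ we will use the following remark several times. If $K_0$ is algebraically closed in $K$, then $\Gamma_K\to\Gamma_{K_0}$ is surjective. Moreover, base change from $K_0$ to $K$ preserves the Galois group of a Galois extension of $K_0$ or of $K_0(T)$.

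\begin{proof}[Proof of Theorem \ref{thm:embedding}]
The Galois extension $E/K(T)$ is defined over a countable subfield $K_0$ which is algebraically closed in $K$. The group $\Gamma_{K_0}$ is a quotient of $\Gamma_K$, so it is small. We may therefore assume that $K\subset\C$.

Each Sylow subgroup $P_\ell$ of $P$ is an $H$-equivariant quotient of $P$, so it is generated by $H$-stable abelian subgroups. Case (a) of Proposition \ref{prop:gluing} gives a Galois extension $F_\ell/K(T)$ containing $E$, with group $P_\ell\rtimes H$, such that $\Gal(F_\ell\Kbar/E\Kbar)=P_\ell$. Let $F$ be the compositum of the $F_\ell$. Its Galois group over $K(T)$ embeds in $P\rtimes H$ and surjects onto $H$. The subgroup $\Gal(F\Kbar/E\Kbar)\subset P$ surjects onto every $P_\ell$, and so equals $P$. The theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:supersolvable}]
By Lemma \ref{lem:char p} we may assume that $K$ has characteristic $0$. We argue by induction on $|G|$. Let $\ell$ be the largest prime dividing $|G|$. As $G$ is supersolvable, its Sylow $\ell$-subgroup $P$ is normal \cite[VI.9]{Huppert}, and $G=P\rtimes H$ for some subgroup $H$ of order prime to $\ell$. By induction there is a regular Galois extension $E/K(T)$ with group $H$. By Theorem \ref{thm:embedding}, it is enough to show that $P$ is generated by $H$-stable cyclic subgroups.

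The chief factors of $G$ have prime order. By Maschke's theorem, $P/\Phi(P)$ is therefore a direct sum of $H$-stable lines. Let $W$ be one of them, and let $P_1\subset P$ be minimal among the $H$-stable subgroups whose image is $W$. The surjection $P_1/\Phi(P_1)\to W$ has an $H$-equivariant section. The preimage in $P_1$ of the image of this section is $H$-stable and maps onto $W$, so it equals $P_1$. Thus $P_1/\Phi(P_1)$ is a line, and $P_1$ is cyclic. As $W$ varies, these cyclic subgroups generate $P$ modulo $\Phi(P)$, and hence generate $P$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:few classes}]
Let $K_0$ be the algebraic closure of $\Q$ in $K$. Then $K_0(\mu_\ell)$ is algebraically closed in $K(\mu_\ell)$, so it too has finitely many $\ell$th power classes. Embed $K_0$ in $\C$. Case (b) of Proposition \ref{prop:gluing}, with $H=1$, shows that every finite $\ell$-group is regular over $K_0$, and hence over $K$.
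\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:many classes}]
Let $P$ be a finite $\ell$-group, generated by cyclic subgroups $C_1,\dots,C_d$.

Suppose first that $K$ has finitely many $\ell$-finite places. Then $H^2(K,\Z/\ell)$ is finite by Lemma \ref{lem:finite H2}. Let $\Gamma$ be the maximal pro-$\ell$ quotient of $\Gamma_K$. The kernel of $\Gamma_K\to\Gamma$ has no nontrivial homomorphism to $\Z/\ell$, so inflation embeds $H^2(\Gamma,\F_\ell)$ in $H^2(K,\Z/\ell)$. The group $H^1(\Gamma,\F_\ell)$ is infinite by hypothesis. By Proposition \ref{prop:few relations}, $P$ is a quotient of $\Gamma$.

Otherwise, choose distinct $\ell$-finite places $v_1,v_1',\dots,v_d,v_d'$ of $K$. Let $k\subset K$ be a number field on which they remain distinct and for which the $\ell$-parts of their local degrees have reached their maximal values. For each of these places $v$, the subgroup $\Gamma_{K_v}\subset\Gamma_{k_v}$ has index prime to $\ell$, so the two groups have the same image under any homomorphism from $\Gamma_{k_v}$ to $P$. Let $\rho:\Gamma_k\to P$ be given by Lemma \ref{lem:Grunwald}. Then $\rho(\Gamma_K)$ contains a conjugate of each $C_j$. It therefore surjects onto $P/\Phi(P)$, and so equals $P$.
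\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Hilbertian}]
Let $P$ be a finite $\ell$-group. If $L$ has positive characteristic, apply Lemma \ref{lem:char p} and the Hilbertian property. Otherwise let $K$ be the algebraic closure of $\Q$ in $L$. It contains $\mu_\ell$, and it has no orderings if $\ell=2$.

If $K$ has finitely many $\ell$th power classes, then $P$ is regular over $K$ by Theorem \ref{thm:few classes}. As $L$ is Hilbertian, $P$ is a Galois group over $L$. If $K$ has infinitely many $\ell$th power classes, then by Kummer theory and Theorem \ref{thm:many classes}, $P$ is a Galois group over $K$. As $K$ is algebraically closed in $L$, it is also a Galois group over $L$.
\end{proof}

\begin{remark}
For $\ell=2$, the proof only requires that the field of algebraic numbers in $L$ have finitely many orderings. The Hilbertian property was used only to specialize a regular extension, so the same argument proves the dichotomy stated after Theorem \ref{thm:many classes}.
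\end{remark}

\begin{proof}[Proof of Corollary \ref{cor:larger class}]
In positive characteristic, both statements follow from Lemma \ref{lem:char p}. In characteristic $0$ we argue by induction on $|G|$.

Suppose that $N\subset\Phi(G)$. Then $G/\Phi(G)$ is supersolvable in case (1) and nilpotent in case (2), and hence so is $G$ \cite[III.3 and VI.8]{Huppert}. In case (1) we apply Theorem \ref{thm:supersolvable}. In case (2) we apply Theorem \ref{thm:Hilbertian} to each Sylow subgroup and take the compositum.

Otherwise, choose a normal subgroup $M$ of $G$ which is minimal subject to $N\cap\Phi(G)\subsetneq M\subset N$. As $G$ is solvable, $M/(M\cap\Phi(G))$ is abelian, so $M$ is nilpotent by Gasch\"utz's theorem \cite[III.3]{Huppert}. Its Sylow subgroups are abelian, so $M$ is abelian. Since $M\not\subset\Phi(G)$, there is a proper subgroup $H$ with $G=MH$, and $G$ is a quotient of $M\rtimes H$. The induction hypothesis applies to $H$ and its normal subgroup $N\cap H$. In case (1) we then realize $M\rtimes H$ by Theorem \ref{thm:embedding}. In case (2) we use the fact that a finite split embedding problem with abelian kernel over a Hilbertian field has a proper solution \cite[\S16.4]{FJ}.
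\end{proof}

\begin{thebibliography}{99}

\bibitem{AB} N.~Alon and R.~Beigel, \textit{Lower bounds for approximations by low degree polynomials over $\Z_m$}, Proc. 16th IEEE Conference on Computational Complexity (2001), 184--187.

\bibitem{Basten} S.~Basten, \textit{The arithmetic lifting property for nilpotent groups}, Dissertation, Universit\"at Heidelberg, 2011.

\bibitem{Bragg} D.~Bragg, \textit{Automorphism groups of curves over arbitrary fields}, arXiv preprint, 2023.

\bibitem{DD} P.~D\`ebes and B.~Deschamps, \textit{The regular inverse Galois problem over large fields}, in Geometric Galois Actions 2, London Math. Soc. Lecture Note Ser. 243, Cambridge Univ. Press, 1997, 119--138.

\bibitem{Dentzer} R.~Dentzer, \textit{On geometric embedding problems and semiabelian groups}, Manuscripta Math. \textbf{86} (1995), 199--216.

\bibitem{FJ} M.~D.~Fried and M.~Jarden, \textit{Field Arithmetic}, 3rd ed., Springer, 2008.

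\bibitem{Harbater} D.~Harbater, \textit{Galois coverings of the arithmetic line}, in Number Theory (New York, 1984--1985), Lecture Notes in Math. 1240, Springer, 1987, 165--195.

\bibitem{HW} Y.~Harpaz and O.~Wittenberg, \textit{Z\'ero-cycles sur les espaces homog\`enes et probl\`eme de Galois inverse}, J. Amer. Math. Soc. \textbf{33} (2020), 775--805.

\bibitem{Huppert} B.~Huppert, \textit{Endliche Gruppen I}, Springer, 1967.

\bibitem{IL} B.-H.~Im and M.~Larsen, \textit{Some applications of the Hales--Jewett theorem to field arithmetic}, Israel J. Math. \textbf{198} (2013), 35--47.

\bibitem{JK} M.~Junker and J.~Koenigsmann, \textit{Schlanke K\"orper (slim fields)}, J. Symbolic Logic \textbf{75} (2010), 481--500.

\bibitem{Koenigsmann} J.~Koenigsmann, \textit{The regular inverse Galois problem over non-large fields}, J. Eur. Math. Soc. \textbf{6} (2004), 425--434.

\bibitem{LP} F.~Legrand and E.~Paran, \textit{Automorphism groups over Hilbertian fields}, J. Algebra \textbf{503} (2018), 1--7.

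\bibitem{NSW} J.~Neukirch, A.~Schmidt and K.~Wingberg, \textit{Cohomology of Number Fields}, 2nd ed., Springer, 2008.

\bibitem{Pop} F.~Pop, \textit{Embedding problems over large fields}, Ann. of Math. (2) \textbf{144} (1996), 1--34.

\bibitem{Ramsey} F.~P.~Ramsey, \textit{On a problem of formal logic}, Proc. London Math. Soc. (2) \textbf{30} (1930), 264--286.

\bibitem{Ye} J.~Ye, \textit{The regular inverse Galois problem over fields avoiding a curve}, arXiv:2610.19689.

\end{thebibliography}

\end{document}
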